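# A square-root bound for online directed spanners and Steiner forests

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grigorescu, Lin and Quanrud gave a polynomial-time $\tilde O(n^{4/5})$-competitive algorithm for online directed pairwise spanners with unit costs and arbitrary lengths. We improve the ratio to $O(n^{3/5+\varepsilon})$ in polynomial time, and to $\tilde O(\sqrt n)$ with no time bound. For unit costs we attain $\tilde O(\sqrt n)$ in polynomial time for online directed Steiner forest, online distance preservers, and offline pairwise spanners. Each of these beats the best previous *offline* ratio. For arbitrary costs and lengths we obtain $O(n^{2/3+\varepsilon})$, the first competitive ratio sublinear in $n$.

## 1. The problem and the results

Let $G=(V,E)$ be a simple digraph on $n\ge2$ vertices, with nonnegative rational edge lengths $\ell$ and costs $c$. Requests $(s,t,d)$ with $s\ne t$ and $d\ge\operatorname{dist}_G(s,t)$ arrive one at a time, at most one for each ordered pair. After each request, the algorithm must irrevocably buy edges so that its subgraph $H$ has $\operatorname{dist}_H(s,t)\le d$. This is the *online pairwise spanner* problem.

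The *distance preserver* problem is the case $d=\operatorname{dist}_G(s,t)$. *Directed Steiner forest* (DSF) is the further special case in which all lengths are zero.

We write $\mathrm{OPT}$ for the offline optimum and $\tau$ for the number of *terminals*, that is, endpoints of requests. With unit costs, $\tau\le2\,\mathrm{OPT}$. Our algorithms are randomized and always serve every request. Ratios are in expectation against an oblivious adversary, and $\tilde O$ hides powers of $\log n$.

**Theorem 1.** With unit costs and arbitrary lengths, ratio $\tilde O(\sqrt n)$ is achievable:

- (a) in polynomial time, for online distance preservers and hence online DSF;
- (b) in polynomial time, for offline pairwise spanners;
- (c) with no bound on running time, for online pairwise spanners.

In addition:

- (d) If lengths are integers bounded by $n^{O(1)}$ and $0<\zeta\le1$, a polynomial-time online algorithm pays $\tilde O(\sqrt{n/\zeta})\,\mathrm{OPT}$ and guarantees $\operatorname{dist}_H(s,t)\le d+\zeta\,(d-\operatorname{dist}_G(s,t))$.

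**Theorem 2.** For each fixed $\varepsilon>0$, online pairwise spanners with arbitrary lengths admit polynomial-time algorithms with ratio

- (a) $O(n^{3/5+\varepsilon})$ for unit costs;
- (b) $O(n^{2/3+\varepsilon})$ for arbitrary costs.

The table gives the best previous bounds in terms of $n$ that we know of.

| Problem | Previous | New |
|---|---|---|
| Online spanner, unit costs | $\tilde O(n^{4/5})$; $\tilde O(n^{2/3+\varepsilon})$ for unit lengths [GLQ] | $O(n^{3/5+\varepsilon})$; $\tilde O(\sqrt n)$ with no time bound |
| Online preserver, unit costs | as above | $\tilde O(\sqrt n)$ |
| Online DSF, unit costs | $O(n^{3/5+\varepsilon})$ [BL] | $\tilde O(\sqrt n)$ |
| Online DSF or spanner, any costs | nothing sublinear | $O(n^{2/3+\varepsilon})$ |
| Offline spanner, unit costs | $\tilde O(n^{4/5})$ [GLQ]; $O(n^{3/5+\varepsilon})$ for unit lengths or preservers [CDKL] | $\tilde O(\sqrt n)$ |
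| Offline DSF, unit costs | $O(n^{4/7+\varepsilon})$ [AB] | $\tilde O(\sqrt n)$ |
| Offline spanner, any costs | $\tilde O(n^{4/5+\varepsilon})$ for polynomially bounded integer lengths [GKL] | $O(n^{2/3+\varepsilon})$ |

For arbitrary costs and $k$ requests, online ratio $\tilde O(k^{1/2+\varepsilon})$ was known for DSF [CEKP] and for spanners with polynomially bounded integer lengths [GKL]. A ratio sublinear in $n$ was asked for in [GLQ]. It is still recorded as unknown in [HLMT], which proves a lower bound of $\exp(\Omega(\sqrt{\log n}))$. Theorem 2(b) answers the question and matches the best offline DSF ratio [BBMRY]. We do not know whether Theorem 1(c) can be achieved in polynomial time.

**The main idea.** Round the flow LP with oversampling factor $\alpha$. We show that every request left unserved has, for some $R$, about $\alpha R$ vertices through which it can be served by buying $O(R)$ more edges. So at scale $R$ it suffices to sample about $n/(\alpha R)$ hubs, and joining a terminal to a hub costs $R$. The factors of $R$ cancel, and the total cost is $\tilde O(\alpha+n/\alpha)\,\mathrm{OPT}$.

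## 2. Two tools

Paths are simple. For a vertex $u$ on a path $P$, let $\ell_P(u)$ be the length of $P$ up to $u$. An $s$–$t$ path is *feasible* for $(s,t,d)$ if its length is at most $d$. We write $z(A)=\sum_{a\in A}z_a$, and $B[U]$ for the edges of $B$ with both ends in $U$.

### Online fractional solutions

A vector $x$ *supports* a family $\mathcal Q$ of sets if some distribution on $\mathcal Q$ contains each item $a$ with probability at most $x_a$. The following is a version of the online covering method of [BN, GLQ].

**Lemma 1.** Let $X$ be a set of $m\le n^{O(1)}$ items with integer prices $1\le\pi_a\le n^{O(1)}$. Nonempty families of nonempty subsets of $X$ arrive online. Each has a polynomial-time oracle that, given weights $z\ge0$, returns a member of at most twice the minimum weight.

A deterministic polynomial-time algorithm maintains a rational, nondecreasing vector $x\ge n^{-O(1)}$ that supports all families seen so far. It satisfies $\pi\cdot x=O(\log n)\,\pi(X^*)$ for every $X^*$ containing a member of each family.

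*Proof.* Keep $x=2y$, starting from $y_a=1/(m\pi_a)$. For the current family $\mathcal Q$, run the ellipsoid method on
$$z\in[0,1]^X,\qquad y\cdot z\le\tfrac12,\qquad z(Q)\ge1\quad(Q\in\mathcal Q),$$
testing the last constraints only on the set returned by the oracle. If the system is infeasible, LP duality shows that $2y$ supports $\mathcal Q$.

Otherwise, double the accepted point and truncate its coordinates at 1. This gives $z\in[0,1]^X$ with $y\cdot z\le1$ and $z(Q)\ge1$ for all $Q\in\mathcal Q$. Replace $y_a$ by $y_a(1+z_a/\pi_a)$, rounded up to a multiple of $1/(m\pi_a)$, and repeat.

An update raises $\pi\cdot y$ by at most 2. It raises $\sum_{a\in X^*}\pi_a\ln y_a$ by at least $z(X^*)/2\ge1/2$. After $N$ updates in total, therefore,
$$\pi\cdot y\le2N+1\qquad\text{and}\qquad N/2\le\pi(X^*)\ln\big(m(2N+1)\big).$$
Hence $N=O(\pi(X^*)\log n)$. ∎

For the family of feasible paths, the oracle is the restricted shortest path FPTAS [LR]. It finds a path of length at most $d$ whose weight is within any prescribed factor greater than 1 of the minimum among such paths.

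### Sampling

Draw independent uniform thresholds $\xi_e\in[0,1]$ once. The *$\alpha$-sample* of $x$ is
$$F=\{e:\xi_e\le\alpha x_e\}.$$
It grows as $x$ grows. Since $x$ does not depend on the thresholds, edges are sampled independently at each fixed time. The next lemma follows the counting argument of [BBMRY].

**Lemma 2.** For each $U\subseteq V$, fix a family $\mathcal B_U$ of at most $e^{b|U|}$ subsets of $E[U]$. With probability at least $1-n^{-6}$, for all $U$, every $B\in\mathcal B_U$ disjoint from $F$ satisfies
$$x(B)\le(b+8\ln n)|U|/\alpha .$$

*Proof.* We have $\Pr[B\cap F=\emptyset]\le e^{-\alpha x(B)}$. A union bound gives failure probability at most $\sum_{N\ge1}n^Ne^{bN}e^{-(b+8\ln n)N}\le n^{-6}$. ∎

An edge $uv$ *violates* a potential $\phi:V\to\mathbb R\cup\{\infty\}$ if $\phi(v)>\phi(u)+\ell(uv)$. We will use the following count:
$$\text{as }\phi\text{ varies, at most }n^{3|U|}\text{ sets of violating edges occur inside }U.\tag{1}$$
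To see this, fix the vertices of $U$ with infinite potential, in one of $2^{|U|}$ ways. Choose one potential for each set that occurs. For small $\sigma>0$, these lie in distinct open cells of the arrangement of hyperplanes $\phi(v)-\phi(u)=\ell(uv)+\sigma$. There are at most $(|E|+1)^{|U|}\le n^{2|U|}$ cells.

## 3. The hub lemma

For $F\subseteq E$, let $\delta_r(u,v)=\delta^F_r(u,v)$ be the minimum length of a $u$–$v$ walk that uses at most $r$ edges outside $F$. It is computable by dynamic programming. Every edge $uu'$ satisfies
$$\delta_{r+1}(s,u')\le\delta_r(s,u)+\ell(uu').\tag{2}$$
If $uu'\in F$, the same holds with $\delta_r$ on the left.

For a request $(s,t,d)$, put
$$V_r=\{v:\delta_r(s,v)+\delta_r(v,t)\le d\}.$$
Let $\mathcal R=\{1,2,4,\dots,2^{\lceil\log_2n\rceil}\}$.

**Lemma 3 (hub lemma).** There is $\Gamma=\log^{O(1)}n$ with the following property. Suppose $x$ supports the feasible paths of $(s,t,d)$, and $F$ is its $\alpha$-sample. With probability at least $1-n^{-6}$, either $\operatorname{dist}_F(s,t)\le d$, or $|V_R|\ge\alpha R/\Gamma$ for some $R\in\mathcal R$.

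We first show that a path with few violations of suitable potentials can be replaced by one with few edges outside $F$.

**Lemma 4.** Fix $F$, a vertex $s$, integers $h,J\ge1$ and $R_0\ge0$, and reals $\eta>0$ and $\gamma\ge0$. Put $R=R_0+2hJ$ and
$$\phi_j(u)=\min_{0\le i\le2h}\Big(\delta_{R_0+2hj+i}(s,u)+i\,2^j\eta/h\Big)\qquad(0\le j<J).$$
No edge of $F$ violates any $\phi_j$.

Let $P$ be an $s$–$v$ path on which all but at most $h$ edges $uu'$ satisfy $\phi_j(u')\le\phi_j(u)+\ell(uu')+\gamma$ for every $j$. Then at least one of the following holds:

- (A) $\delta_R(s,v)\le\ell(P)+n\gamma+\eta$.
- (B) Some $u\in P$ has $\delta_R(s,u)\le\ell_P(u)+n\gamma+\eta-2^J\eta$.

*Proof.* The first assertion follows from the version of (2) for edges of $F$.

Call the at most $h$ excluded edges *exceptional*. Let $p(u)$ be $\ell_P(u)$ plus $\gamma$ times the number of edges of $P$ before $u$. For $0\le j\le J$, call $u\in P$ a *$j$-checkpoint* if
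$$\delta_{R_0+2hj}(s,u)\le p(u)+\eta-2^j\eta .$$
The vertex $s$ is a 0-checkpoint, and a $J$-checkpoint gives (B). So assume that the largest $j$ for which $P$ has a $j$-checkpoint $u_0$ is less than $J$.

For $u$ at or after $u_0$, let $f(u)\le h$ count the exceptional edges between $u_0$ and $u$. We prove by induction along $P$ that
$$\phi_j(u)\le p(u)+\eta-2^j\eta+f(u)\,2^j\eta/h.\tag{3}$$
At $u_0$, take $i=0$.

Suppose (3) holds at $u$, so that $\phi_j(u)\le p(u)+\eta$. If the minimum defining $\phi_j(u)$ were attained at $i=2h$, then $u$ would be a $(j+1)$-checkpoint. So it is attained at some $i<2h$. By (2), the next vertex $u'$ satisfies
$$\phi_j(u')\le\phi_j(u)+\ell(uu')+2^j\eta/h .$$
This gives (3) at $u'$ if $uu'$ is exceptional. Otherwise the hypothesis on $P$ gives it.

Finally, $\delta_R(s,v)\le\phi_j(v)\le p(v)+\eta$, which implies (A). ∎

**Lemma 5.** Suppose $x$ supports the feasible paths of $(s,t,d)$. There are $J=O(\log n)$, $b=O(\log^3n)$, a distribution $\mu$ on feasible paths with edge marginals at most $2x$, and families $\mathcal B_U$ of size at most $e^{b|U|}$, with the following property. For every $F\subseteq E$ and every integer $0\le h\le n$, there is a set $B\subseteq E\setminus F$ such that:

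1. $B[U]\in\mathcal B_U$ for every $U$.
2. Every path in the support of $\mu$ with at most $h$ edges in $B$ has all its vertices in $V_{2hJ}$.

*Proof for integer lengths at most $W$, where $1\le W\le n^{O(1)}$.* This case includes DSF. Section 6 treats arbitrary lengths.

Let $\mu$ be a distribution witnessing that $x$ supports the request, and let $J=\lceil\log_2(nW)\rceil+1$.

For $h\ge1$, take the potentials of Lemma 4 with $R_0=\gamma=0$ and $\eta=1/2$. Alternative (B) would give a negative distance. So by (A) and integrality, a path $P$ from $s$ with at most $h$ violating edges has $\delta_{2hJ}(s,v)\le\ell_P(v)$ for every $v\in P$. For $h=0$, the single potential $\delta_0(s,\cdot)$ gives the same conclusion.

Do the same from $t$ in the reversed graph, and let $B$ consist of all edges violating one of these at most $2J$ potentials. Adding the two distance bounds gives property 2. By (1), property 1 holds with $b=6J\ln n$. ∎

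*Proof of Lemma 3.* Apply Lemma 2 to the families of Lemma 5. Assume that its conclusion holds and that $\operatorname{dist}_F(s,t)>d$. Then $V_0=\emptyset$.

For a feasible path $P$, let $R(P)$ be the least $R\in\mathcal R$ such that all vertices of $P$ lie in $V_R$. It exists because $P$ has fewer than $n$ edges. Choose $R$ with $\Pr_\mu[R(P)=R]\ge1/|\mathcal R|$. Put $h=\lfloor R/(4J)\rfloor$ and take $B$ from Lemma 5.

Consider a path $P$ in the support of $\mu$ with $R(P)=R$. If it had at most $h$ edges in $B$, it would lie in $V_{2hJ}$. For $R\ge2$ this contradicts the minimality of $R(P)$, since $2hJ\le R/2$. For $R=1$ it contradicts $V_0=\emptyset$.

So $P$ has at least $h+1>R/(4J)$ edges in $B$, all of them inside $V_R$. Hence
$$\frac{R}{4J|\mathcal R|}\le\mathbb E_\mu\big|P\cap B[V_R]\big|\le2\,x(B[V_R])\le\frac{2(b+8\ln n)|V_R|}{\alpha}.$$
Take $\Gamma=8J|\mathcal R|(b+8\ln n)$. ∎

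## 4. Proof of Theorem 1

### The common algorithm

For each $R\in\mathcal R$, form a hub set $S_R$ by including each vertex independently with probability $\min\{1,5\Gamma\ln n/(\alpha R)\}$.

A *link* is a triple $(u,v,R)$ in which one of $u,v$ is a terminal and the other belongs to $S_R$. Its *weight* is $R$. To *refresh* a link is to buy a path attaining the current value of $\delta^F_R(u,v)$. Since $F$ is already bought, this costs at most $R$.

On a request $(s,t,d)$, do the following.

1. Update $x$ by Lemma 1, with unit prices and the family of feasible paths. Buy its $\alpha$-sample $F$. If $\operatorname{dist}_F(s,t)\le d$, stop.
2. If there are $R\in\mathcal R$ and $v\in S_R\cap V_R$, choose the first such pair and *call* the links $(s,v,R)$ and $(v,t,R)$. A called link $(u,u',R)$ *misses* if $\operatorname{dist}_H(u,u')>\delta^F_R(u,u')$. Refresh each link that misses.
3. If there is no such pair, buy a shortest $s$–$t$ path.

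Every request is served. By Lemma 3, step 3 has probability $O(n^{-5})$ per request, so its total expected cost is $O(1)$.

Let $\Pi$ be the total weight of all links. Then $\Pi\le2\tau\sum_RR|S_R|$, so
$$\mathbb E|F|=O(\alpha\log n)\,\mathrm{OPT},\qquad\mathbb E\,\Pi=\tilde O(n/\alpha)\,\mathrm{OPT}.\tag{4}$$
It remains to bound repeated refreshes, which can occur because $\delta^F_R$ decreases as $F$ grows. In parts (a)–(c), take $\alpha=\sqrt n$.

### Parts (a), (b) and (d)

**(a)** If $d=\operatorname{dist}_G(s,t)$ and $v\in V_R$, the triangle inequality forces $\delta_R(s,v)=\operatorname{dist}_G(s,v)$ and $\delta_R(v,t)=\operatorname{dist}_G(v,t)$. So each link is refreshed at most once, and (4) finishes the proof.

**(b)** Compute the final $x$ and $F$ before serving any request. Again each link is refreshed at most once.

**(d)** Refresh a called link only if
$$\operatorname{dist}_H(u,u')-\operatorname{dist}_G(u,u')>(1+\zeta)\big(\delta_R(u,u')-\operatorname{dist}_G(u,u')\big).$$
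After the first refresh, the left side is a nonnegative integer bounded by $n^{O(1)}$. Each later refresh requires it to be positive and reduces it by a factor of more than $1+\zeta$. So a link is refreshed $O(\zeta^{-1}\log n)$ times, and $\alpha=\sqrt{n/\zeta}$ gives the stated cost.

Adding the guarantees of the two called links gives $\operatorname{dist}_H(s,t)\le(1+\zeta)d-\zeta\operatorname{dist}_G(s,t)$.

### Part (c)

We buy extra edges that protect most links against the future growth of $F$. The tool is the stable lottery argument of [CJMW].

**Lemma 6.** Suppose finitely many weighted voters each assign a loss to every option in a finite set. For every $q\ge1$ there is a distribution on $q$-tuples of options with the following property. For every option $A^*$, the voters who give $A^*$ a strictly smaller loss than all $q$ drawn options have, in expectation, at most a $1/(q+1)$ fraction of the weight.

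*Proof.* By the minimax theorem, it suffices to answer a known distribution of $A^*$. Draw $q$ independent samples from that distribution. By symmetry, each voter finds $A^*$ strictly best among the $q+1$ options with probability at most $1/(q+1)$. ∎

Insert edges into $F$ one at a time, and call $|F|$ the *time*. Put $q=\lceil\log_2n^2\rceil$. For $0\le j\le q$, a *level-$j$ window* is an interval $[a2^j,(a+1)2^j)\subseteq[0,2^q)$ with $a$ an integer.

Add the following step to the algorithm. Perform it as soon as time reaches the start of the second half of a level-$j$ window, for $j\ge1$.

- The voters are the links that missed during the first half, with their weights.
- The options are the sets $A$ of at most $2^{j-1}$ edges. The link $(u,v,R)$ has loss $\delta^{F\cup A}_R(u,v)$.
- Draw $q$ options by Lemma 6 and buy their union $\bar A$. For each voter, buy a path attaining $\delta^{F\cup\bar A}_R(u,v)$.

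These purchases enter $H$ but not $F$.

Condition on the thresholds and the hubs. This fixes $\Pi$, the evolution of $F$, and all calls. In particular, it fixes the set $A^*$ of edges that enter $F$ during the rest of a given window, and $A^*$ is an option. A voter can miss in the second half only if it strictly prefers $A^*$ to every drawn option. So the expected weight of links that miss in both halves is at most $1/(q+1)$ times the expected weight of those that miss in the first half.

Let $N_j$ be the expected sum, over all level-$j$ windows, of the weight of the distinct links that miss in the window. Inclusion–exclusion gives
$$N_{j-1}\le N_j+\frac{N_{j-1}}{q+1},\qquad\text{that is,}\qquad N_{j-1}\le(1+1/q)N_j .$$
Since $N_q\le\Pi$, every $N_j$ is at most $e\Pi$. There are three costs to count.

- A link misses at most once at each time, so ordinary refreshes cost at most $N_0\le e\Pi$.
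- Paths bought for voters cost at most $\sum_{j<q}N_j\le eq\Pi$.
- At level $j$ there are at most $|F|/2^{j-1}$ draws, each buying at most $q2^{j-1}$ edges. Over all levels this costs at most $q^2|F|$.

With (4), this proves (c). ∎

## 5. Proof of Theorem 2

Offline algorithms [FKN, BBMRY, CDKL] distinguish requests whose optimal path is cheap from those whose optimal path is expensive. They serve the latter by junction trees [CEGS], which were brought online in [CEKP]. An online algorithm does not know which case applies, so we let a single fractional solution choose.

**Proposition 7.** Fix an integer $D\ge1$. Let the costs be integers in $[1,2n^2]$, and let $1\le T\le n$ and $1\le L\le2n^3$ be integers. There is a polynomial-time online algorithm with expected cost
$$\tilde O\big(T\cdot\mathrm{OPT}+n^{1/D}\,\mathrm{OPT}^2/L+\tau Ln/T\big).$$

### Proof of Proposition 7

For integers $1\le b\le2n^3$, let $P(u,v,b)$ be a fixed shortest $u$–$v$ path among those of cost at most $b$. It is computable by dynamic programming. If there is no such path, its length is taken to be infinite.

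**Thick requests.** Put
$$U=\{v:\ell(P(s,v,L))+\ell(P(v,t,L))\le d\}.$$
Every feasible path of cost at most $L$ lies in $U$. Call the request *thick* if $|U|>T$, and *thin* otherwise.

At the start, sample hubs independently with probability $\min\{1,5\ln n/T\}$. For a thick request, $U$ contains a hub $v$ except with probability $n^{-5}$. Buy $P(s,v,L)$ and $P(v,t,L)$. Each such path is determined by a terminal, a hub and a direction, so the total expected cost is $\tilde O(\tau Ln/T)$.

**Routes for thin requests.** For each $r\in V$, build a tree $\mathcal T_r^+$. Its nodes are the sequences $(v_1,b_1,\dots,v_i,b_i)$ with $0\le i\le D$ for which all paths $P(v_{j-1},v_j,b_j)$ exist, where $v_0=r$. The parent of a node is obtained by deleting its last pair.

A node *ends* at $v_i$, and its *length* is the total length of its $i$ paths. Buying a non-root node means buying its last path. Define $\mathcal T_r^-$ in the same way in the reversed graph. These trees have $n^{O(D)}$ nodes.

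Apply Lemma 1 with two kinds of items: edges $e$, with price $Tc_e$, and non-root nodes, with price $b_i$. The family of a thin request consists of the following sets.

- *Edge routes* are the feasible paths inside $U$.
- *Junction routes* are given by a vertex $r$, a node of $\mathcal T_r^-$ ending at $s$, and a node of $\mathcal T_r^+$ ending at $t$, of total length at most $d$. The route consists of the non-root nodes on the two root paths.

There is always a junction route with $r=s$. Junction routes can be enumerated, so the required oracle exists.

**A cheap set of items.** We claim that
$$\pi\cdot x=\tilde O\big(T\cdot\mathrm{OPT}+n^{1/D}\,\mathrm{OPT}^2/L\big).\tag{5}$$
Fix an optimal solution $H^*$ and a feasible path in $H^*$ for each request. The edges of $H^*$ have total price $T\cdot\mathrm{OPT}$. They contain an edge route for each thin request whose fixed path costs at most $L$.

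A random edge of $H^*$, chosen in proportion to its cost, lies on any given one of the remaining paths with probability greater than $L/\mathrm{OPT}$. So some set of $O((\mathrm{OPT}/L)\log n)$ vertices meets all these paths. For each such vertex $r$, take shortest-path in- and out-arborescences of $H^*$ at $r$. Each costs at most $\mathrm{OPT}$.

We represent an out-arborescence $Y$ in $\mathcal T_r^+$ by height reduction [Z, HRZ], in a form that respects lengths. Put $q=\lceil n^{1/D}\rceil$ and list the vertices of $Y$ in preorder. For $0\le i\le D$, cut the list into consecutive level-$i$ blocks of size $q^{D-i}$, the last possibly shorter. Let $a(I)$ be the lowest common ancestor in $Y$ of block $I$.

Assign the root of $\mathcal T_r^+$ to the level-0 block. For a block $I$ with parent block $I'$, extend the node of $I'$ by $(a(I),b)$, where $b$ is the cost of the path in $Y$ from $a(I')$ to $a(I)$. If $a(I)=a(I')$, keep the node of $I'$. The singleton block $\{v\}$ then receives a node that ends at $v$ and has length at most $\operatorname{dist}_Y(r,v)$.

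The vertices below an edge $e$ of $Y$ form an interval $I_e$ of the list. The path from $a(I')$ to $a(I)$ uses $e$ exactly when $I\subseteq I_e$ and $I'\not\subseteq I_e$. This holds for at most $2q$ blocks per level. So the chosen nodes have total price at most $2qD\cdot c(Y)$.

In-arborescences are symmetric. The chosen nodes contain a junction route for every remaining thin request, and Lemma 1 gives (5).

Now fix a thin request and a distribution witnessing that $x$ supports its family. At least half the mass is on one kind of route. The algorithm always runs both of the following roundings.

**Rounding edge routes.** Buy the $\alpha$-sample $F$ of the edge coordinates of $x$, with $\alpha=23T\ln n$. Its expected cost is $O(\log n)\,\pi\cdot x$.

Suppose edge routes have mass at least $1/2$ and $\operatorname{dist}_F(s,t)>d$. Every edge route then contains an edge that violates $\operatorname{dist}_F(s,\cdot)$. So the violating edges inside $U$ have $x$-weight at least $1/2$, and none of them is in $F$. By (1) and Lemma 2, their weight is at most $11T\ln n/\alpha<1/2$, except with probability $n^{-6}$.

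**Rounding junction routes.** We use the tree rounding of [GKR], made online in the spirit of [AAABN].

Let $\mathcal P$ consist of $1,\frac12,\frac14,\dots$, continued until a value is below $1/(4n)$ and below every initial $x_a$. Then $|\mathcal P|=O(\log n)$. Let $\bar x_a$ be the least member of $\mathcal P$ that is at least $\min\{1,x_a\}$, so that $\bar x_a\le2x_a$.

After each thin request, run the following experiment for each $r\in V$ and $\beta\in\mathcal P$. For a node $a$ of $\mathcal T_r^\pm$, let $p(a)$ be the minimum of $\beta$ and the values $\bar x$ of the non-root nodes on the root path of $a$. Keep both roots together with probability $\beta$. If the parent $a'$ of $a$ is kept, keep $a$ with probability $p(a)/p(a')$. Buy all kept non-root nodes.

Coins are reused over time. The root coin is indexed by $(r,\beta)$. The coin of $a$ is indexed by $a$, $\beta$, and the list of values $\bar x$ along its root path. So a node has at most $|\mathcal P|^{D+1}$ indices. An index of $a$ determines the indices of its ancestors, so it defines one fixed event of being kept. For an index that occurs, this event has probability $p(a)$, which is at most twice the final $x_a$. The total expected cost is therefore $\tilde O(\pi\cdot x)$.

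Suppose junction routes have mass at least $1/2$, and let $\mu_r$ be the mass of those at $r$. The vertices with $\mu_r\ge1/(4n)$ carry total mass at least $1/4$. Fix one, and choose $\beta\in\mathcal P$ with $\mu_r\le\beta\le2\mu_r$.

As in [CDKL], let $\lambda$ be a median of the length of the in-node among routes at $r$. At least half of their mass has in-length at most $\lambda$. At least half has in-length at least $\lambda$, and hence out-length at most $d-\lambda$. Keeping an in-node from the first group and an out-node from the second serves the request.

For either group, let $\nu$ be the measure it induces on the nodes of the corresponding tree. Its total mass is at least $\beta/4$, and the subtree of any node $a$ has mass at most $p(a)$. Condition on the roots being kept, and put $Z=\sum_{a\text{ kept}}\nu(a)/p(a)$. Writing $\wedge$ for the lowest common ancestor,
$$\mathbb EZ=\frac1\beta\sum_a\nu(a)\ge\frac14,\qquad\mathbb EZ^2=\frac1\beta\sum_{a,a'}\frac{\nu(a)\nu(a')}{p(a\wedge a')}\le(D+1)\,\mathbb EZ .$$
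Hence $\Pr[Z>0]\ge(\mathbb EZ)^2/\mathbb EZ^2\ge1/(4(D+1))$.

The two trees are conditionally independent, so $r$ serves the request with probability at least $\mu_r/(16(D+1)^2)$. Different vertices $r$ are independent, so the failure probability is at most $\exp(-1/(64(D+1)^2))$. Running $O(D^2\log n)$ independent copies reduces it to $n^{-5}$.

Finally, buy a shortest path for any request still unserved. There are at most $n^2$ requests, each needs this with probability $O(n^{-5})$, and a path costs at most $2n^3$. This adds $O(1)$ in expectation. ∎

### Unit costs

Let $T=\lceil n^{3/5}\rceil$. Algorithm 1 is Proposition 7 with $L=\lceil n^{1/5}\rceil$. If $\mathrm{OPT}\le n^{4/5}$, its cost $C_1$ on the whole sequence satisfies $\mathbb EC_1=\tilde O(n^{3/5+1/D})\,\mathrm{OPT}$.

Algorithm 2 is essentially that of [GLQ]. Sample hubs as above, and buy full shortest-path in- and out-arborescences of $G$ at every hub. Define thick and thin using
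$$U=\{v:\operatorname{dist}_G(s,v)+\operatorname{dist}_G(v,t)\le d\}.$$
The arborescences serve a thick request except with probability $n^{-5}$. All feasible paths lie in $U$, so thin requests can be handled by edge routes alone. With the same fallback, the expected cost is $\tilde O(n^{3/5}\,\mathrm{OPT}+n^{7/5})$.

Follow Algorithm 1 until a request would raise its total cost above $n^{7/5}$. From that request on, use Algorithm 2 with fresh randomness. The expected cost is at most
$$\mathbb E\min\{C_1,n^{7/5}\}+\Pr[C_1>n^{7/5}]\cdot\tilde O(n^{3/5}\,\mathrm{OPT}+n^{7/5}).$$
This is $\tilde O(n^{3/5+1/D})\,\mathrm{OPT}$. For $\mathrm{OPT}\le n^{4/5}$, use Markov's inequality. Otherwise use $n^{7/5}<n^{3/5}\,\mathrm{OPT}$. Taking $D>1/\varepsilon$ proves Theorem 2(a).

### Arbitrary costs

Buy all edges of cost zero. At the first request they do not serve, set $\Lambda$ to the least positive edge cost, so that $\Lambda\le\mathrm{OPT}$. Then proceed in phases.

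In a phase, ignore edges of cost greater than $\Lambda$, and give the others costs $c'_e=\lfloor n^2c_e/\Lambda\rfloor+1$. Run a fresh copy of Proposition 7 with $T=\lceil n^{2/3}\rceil$ and $L=\lceil n^{4/3}\rceil$. If $\Lambda\ge\mathrm{OPT}$, the optimum for $c'$ is at most $2n^2$. The expected $c'$-cost on all remaining requests is then at most a known bound $M=\tilde O(n^{8/3+1/D})$.

If a request is infeasible, or would raise the phase's $c'$-cost above $4M$, double $\Lambda$ and begin a new phase with that request. If $\Lambda\ge c(E)$, buy all edges instead. This keeps the number of phases polynomial.

A phase has true cost at most $4M\Lambda/n^2$. A phase with $\Lambda\ge\mathrm{OPT}$ is abandoned with conditional probability at most $1/4$. Summing the two geometric series, for the phases below and above $\mathrm{OPT}$, gives expected cost
$$O(M/n^2)\,\mathrm{OPT}=\tilde O(n^{2/3+1/D})\,\mathrm{OPT}.$$
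This proves Theorem 2(b). ∎

## 6. Lemma 5 for arbitrary lengths

With arbitrary lengths we can no longer use integrality to remove the error in Lemma 4. Instead we modify the path distribution so that each path has slack comparable to its own scale. This section affects only the analysis.

### The distribution

Since $x$ is rational, we may take the supporting distribution to be uniform on a multiset of an even number of feasible paths. The *gap* of two paths $P,Q$ is the maximum of $|\ell_P(v)-\ell_Q(v)|$ over their common vertices. Repeatedly remove a pair with the largest gap.

Set $\theta(v)=\ell_Q(v)$, where $Q$ is a last-removed path through $v$. Set $\theta(v)=0$ if there is no such path. Define reduced lengths
$$w(uv)=\ell(uv)+\theta(u)-\theta(v).$$

Suppose $P,P'$ are removed with gap $\sigma$. For $v\in P$, the path defining $\theta(v)$ was still present at that moment, so $|\ell_P(v)-\theta(v)|\le\sigma$. The same holds for $P'$. Hence $|w(e)|\le2\sigma$ on $P\cup P'$.

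At a vertex attaining the gap, join the shorter prefix to the other path's suffix, and delete cycles. This gives a path in $P\cup P'$ of length at most $d-\sigma$. Let $\mu$ be uniform on these new paths, one for each pair. Its edge marginals are at most $2x$.

Round each nonzero $|w(e)|$ up to a power of two, allowing negative exponents. List these values and zero as $0=\rho_1<\rho_2<\dots<\rho_K$. Pad the list with larger powers of two so that $K=2^q$, where $q=\lceil\log_2n^2\rceil$. Put $E_k=\{e:|w(e)|\le\rho_k\}$. Every path $P$ in the support of $\mu$ then has an index $k$ with
$$P\subseteq E_k\qquad\text{and}\qquad\ell(P)\le d-\rho_k/4.\tag{6}$$

**Claim.** There are $J=O(\log n)$ and a fixed rule that declares each edge *bad* or not, given $O(\log^3n)$-bit labels of its endpoints, with the following property. For every $F$ and every $1\le h\le n$, the vertices can be labelled so that:

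- no edge of $F$ is bad;
- for every $k^*$, every $s$–$v$ path $P\subseteq E_{k^*}$ with at most $h$ bad edges satisfies $\delta_{2hJ}(s,v)\le\ell(P)+\rho_{k^*}/8$.

The Claim implies Lemma 5. Apply it from $s$, and also from $t$ in the reversed graph with $-\theta$ in place of $\theta$. Let $B$ be the union of the two sets of bad edges. By (6), the two errors fit within the slack, which gives property 2. The set $B[U]$ is determined by the labels on $U$, which gives property 1. For $h=0$, use the potentials $\delta_0$ and (1), as in Section 3.

### Proof of the Claim

The label has three parts, and an edge is bad if any part makes it bad. The labels do not depend on $P$ or $k^*$.

Put $\rho=\rho_{k^*}$ and $g_r(u)=\delta_r(s,u)+\theta(s)-\theta(u)$. Thus $g_r(u)$ is the least $w$-length of an $s$–$u$ walk with at most $r$ edges outside $F$. Every prefix of $P$ has $w$-length in $[-n\rho,n\rho]$. We must show that $g_{2hJ}(v)\le w(P)+\rho/8$.

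**Step 1: a coarse bound.** Let $a_k(u)$ be the least number of edges outside $F$ on an $s$–$u$ path in $E_k$. It is nonincreasing in $k$.

Run a binary search at each vertex $u$, starting from $I_0(u)=\{1,\dots,K\}$. At step $i=1,\dots,q$, probe the largest index $m$ in the lower half of $I_{i-1}(u)$. Let $I_i(u)$ be the lower half if $a_m(u)\le(i+1)h$, and the upper half otherwise. The label lists $(k,a_k(u))$ for $k=K$ and for all probed indices. In particular, it lists $\max I_i(u)$ for every $i$.

An edge $uu'$ is bad if there are $k'\le k$ such that $uu'\in E_k$, $u$ lists $k'$, $u'$ lists $k$, and $a_k(u')>a_{k'}(u)$. No edge of $F$ is bad, and such an increase is always at most 1.

Let $I_i^*$ be the interval at depth $i$ of the search tree that contains $k^*$. We show by induction on $i$ that every $u\in P$ satisfies
$$\max I_i(u)\le\max I_i^*\qquad\text{and}\qquad a_{\max I_i(u)}(u)\le(i+1)h.$$
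For $i=0$, note that $a_K(s)=0$ and that $a_K$ increases along $P$ only at bad edges. In the inductive step, the second inequality follows from the search rule and the induction hypothesis.

The first inequality needs proof only when $I_{i-1}(u)=I_{i-1}^*$ and $k^*\le m$, where $m$ is the probed index. Let $u_0$ be the last vertex before $u$ on $P$ whose interval $I_{i-1}(u_0)$ lies below $I^*_{i-1}$. It lists some $k'<m$ with $a_{k'}(u_0)\le ih$. If there is no such vertex, take $u_0=s$, which lists $m$ with value 0. All later vertices up to $u$ list $m$, and $P\subseteq E_m$. So $a_m(u)\le ih+h$, and the search takes the lower half, as required.

At $i=q$ we get $a_{k^*}(u)\le R_1$, where $R_1=(q+1)h$. Therefore
$$g_{R_1}(u)\le n\rho\qquad\text{for all }u\in P.\tag{7}$$
If $\rho=0$ we are done, so assume $k^*\ge2$.

Put $J_0=\lceil\log_2(64n)\rceil$ and $R_2=R_1+2hJ_0$. Call $u$ *deep* if $g_{R_2}(u)\le-2n\rho$.

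**Step 2: $P$ has no deep vertex.** For each $k\ge2$, take the potentials $\phi_{k,j}$ of Lemma 4 with
$$R_0=R_1,\qquad J=J_0,\qquad\eta=\rho_k/16,\qquad\gamma=\gamma_k:=\rho_k/(16n).$$
Put $\psi_{k,j}(u)=\phi_{k,j}(u)+\theta(s)-\theta(u)$. This value lies between $g_{R_2}(u)$ and $g_{R_1}(u)$. So its absolute value is at most $M(u):=\max\{|g_{R_1}(u)|,|g_{R_2}(u)|\}$.

For every $k\ge2$ with $M(u)\le2n\rho_k$ and every $j$, the label records $\hat\psi_{k,j}(u)$, the nearest multiple of $\gamma_k/2$ to $\psi_{k,j}(u)$. The integer multiplier has absolute value at most $64n^2$, and it is zero when $\rho_k>64nM(u)$. The $\rho_k$ are distinct powers of two, so only the first $O(\log n)$ recorded indices $k$ can have nonzero entries. Hence $O(\log^3n)$ bits suffice.

An edge $uu'$ is bad if, for some $(k,j)$ recorded at both ends,
$$\hat\psi_{k,j}(u')>\hat\psi_{k,j}(u)+w(uu')+\gamma_k/2 .$$
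Each rounding error is at most $\gamma_k/4$. So no edge of $F$ is bad. Also, an edge that is not bad satisfies $\phi_{k,j}(u')\le\phi_{k,j}(u)+\ell(uu')+\gamma_k$ whenever both ends record $k$.

If $P$ has no deep vertex, (7) gives $M(u)\le2n\rho$ on $P$, so every vertex of $P$ records $k^*$. Lemma 4 therefore applies. Alternative (B) would give a vertex $u\in P$ with
$$g_{R_2}(u)\le n\rho+\rho/8-4n\rho\le-2n\rho,$$
which is deep. So (A) holds, and $g_{R_2}(v)\le w(P)+\rho/8$.

**Step 3: $P$ has a deep vertex.** For $k\ge2$, consider the $s$–$u$ walks formed by a walk of $w$-length at most $-2n\rho_k$ followed by a possibly empty path in $E_k$. Let $f_k(u)$ be the least number of edges outside $F$ on such a walk.

These walks have $w$-length at most $-n\rho_k$. Two facts follow. First, $f_k(u)$ is nondecreasing in $k$, because $\rho_{k+1}\ge2\rho_k$. Second, $f_k(u)\le r$ implies $g_r(u)\le-n\rho_k$. Also, along an edge of $E_k$, the value $f_k$ increases by at most 1, and it does not increase if the edge is in $F$.

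Put $r_i=R_2+2hi$. For $0\le i\le q$, let $m_i(u)$ be the largest $k$ with $f_k(u)\le r_{i+1}$, if there is one. The label lists $(k,f_k(u))$ for every $k\ge2$ obtained from some $m_i(u)$ by zeroing any number of its lowest binary digits. This takes $O(\log^3n)$ bits.

An edge $uu'$ is bad if, for some $k$ listed at both ends, $uu'\in E_k$ and $f_k(u')>f_k(u)$. No edge of $F$ is bad.

Choose the largest $i$ for which there are $u_0\in P$ and an index $k\ge k^*$, divisible by $2^i$, with $f_k(u_0)\le r_i$. A deep vertex shows that $i=0$ qualifies. Also $i\le q$, since $k\le2^q$.

We show that every $u\in P$ with $f_k(u)\le r_{i+1}$ lists $k$. Let $2^\nu\ge2^i$ be the largest power of two dividing $k$. We have $m_i(u)\ge k$. If $m_i(u)\ge k+2^\nu$, then $f_{k+2^\nu}(u)\le r_{i+1}$. Since $k+2^\nu$ is divisible by $2^{i+1}$, this contradicts the choice of $i$. So $k\le m_i(u)<k+2^\nu$, and zeroing the last $\nu$ digits of $m_i(u)$ gives $k$.

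Now walk along $P$ from $u_0$ to $v$. We claim that $f_k$ stays at most $r_i$ plus the number of bad edges passed. If this holds at one vertex, the next has $f_k\le r_i+h+1\le r_{i+1}$. So both vertices list $k$, and $f_k$ increases only if the edge is bad. Thus $f_k(v)\le r_{q+1}$, and
$$g_{r_{q+1}}(v)\le-n\rho_k\le-n\rho\le w(P).$$

In every case the budget used is at most $r_{q+1}\le2hJ$, where $J=J_0+2(q+1)$. This proves the Claim. Lemma 5, and with it Theorem 1, now holds in full. ∎
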